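\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb,mathrsfs,fullpage,hyperref}
\usepackage[parfill]{parskip}

\title{Minimal Ideals and Character Sheaves on Reductive Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}

\renewcommand{\k}{\mathtt{k}}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\Qlcl}{\overline{\mathbb{Q}}_l}
\newcommand{\D}{\mathscr{D}}
\newcommand{\DG}{\D_G(G)}
\newcommand{\C}{\mathcal{C}}
\newcommand{\CS}{\mathcal{CS}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\X}{\mathcal{X}}
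\newcommand{\oo}{\mathfrak{o}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\DD}{\mathbb{D}^-}
\newcommand{\pH}{{}^p\!H}
\newcommand{\pD}{{}^p\!\D}
\newcommand{\HC}{\mathsf{HC}}
\newcommand{\CH}{\mathsf{CH}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\res}{res}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a connected reductive group over an algebraically closed field $\k$ of characteristic $p>0$, and let $\DG$ be the category of conjugation equivariant $\Qlcl$-complexes on $G$ under convolution with compact support. In this paper, we show that Lusztig's character sheaves are encoded in this monoidal category. We prove that the minimal nonzero thick tensor ideals of $\DG$ are in canonical bijection with Lusztig's families. These ideals take over the role that minimal idempotents play in the theory of Boyarchenko and Drinfeld for unipotent groups. We then describe the character sheaves, and the entire perverse $t$-structure, in terms of convolution alone. It follows that every monoidal autoequivalence of $\DG$ preserves the character sheaves, which answers a question of Deshpande. (We allow semisimple parameters of infinite order, as one must when $G$ is not semisimple.) Finally, we prove that the monoidal category $\DG$ determines $G$ up to a bijective isogeny.
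\end{abstract}

\tableofcontents

\section{Introduction}
The two classical theories of character sheaves start from different places. For a reductive group, Lusztig \cite{L85} constructs character sheaves using a Borel subgroup, and sorts them into families using Kazhdan--Lusztig cells. For a unipotent group $G$, Boyarchenko and Drinfeld \cite{BD08} start from the category $\DG$ and its convolution. They cut this category into pieces using minimal idempotents and show that each piece is the derived category of a modular category. The simple objects of that modular category form an $\mathbb{L}$-packet of character sheaves.

Deshpande \cite{De13} began to extend the second approach to all affine algebraic groups, and in \cite{De16} he carried it out for groups with solvable neutral component. For reductive groups, idempotents are not expected to help: the conjecture of Drinfeld stated in \cite{De13} predicts that $\DG$ then has none besides zero and the unit. In \cite[\S9]{De13}, Deshpande asks whether character sheaves can nevertheless be defined from the braided monoidal structure. In particular, he asks whether they are preserved by all braided autoequivalences of $\DG$ when $G$ is reductive. This paper answers the question for connected reductive groups.

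\subsection{Notation and conventions}
We fix $\k$ and a prime $l\neq p$. As in \cite{De13}, $\D(X)$ is the bounded constructible derived category of $\Qlcl$-sheaves on $X$, and $\D_G(X)$ is its equivariant version. We write $\ast$ for convolution with compact support and $\delta_g$ for the skyscraper sheaf at $g$. Tate twists are omitted. Degrees of complexes of sheaves refer to the perverse $t$-structure unless we say otherwise. A \emph{constituent} of a complex $A$ is a simple subquotient of some $\pH^i(A)$. We put $\Hom^\bullet(A,A')=\bigoplus_i\Hom(A,A'[i])$.

From now on $G$ is connected and reductive, and $\D:=\DG$. We fix a Borel subgroup $B=TU$ with Weyl group $W$, and put $r=\dim T$, $\nu=\dim U$. The following standard facts will be used throughout.
\begin{itemize}
\item Objects of $\D$ commute under convolution with all objects of $\D(G)$.
\item Let $\DD$ be Verdier duality composed with inversion. In both $\D(G)$ and $\D$ we have (\cite[Appendix A]{BD08})
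\begin{equation}\label{adj}
\Hom(X\ast Y,Z)=\Hom(X,[Y,Z]),\quad\text{where } [Y,Z]:=\DD(Y\ast\DD Z).
\end{equation}
\item Since multiplication is affine, Artin's theorem gives
\begin{equation}\label{artin}
\pD^{\geq0}(G)\ast\pD^{\geq0}(G)\subset\pD^{\geq0}(G).
\end{equation}
\item The spaces $\Hom^\bullet$ are finite dimensional in $\D(G)$. In $\D$ they are finitely generated modules over $\Lambda:=\End^\bullet(\delta_1)=H^\bullet(BG)$.
\item The Verdier quotient by the complexes with constituents in a given set inherits a $t$-structure. Its heart is the corresponding Serre quotient.
\end{itemize}
A \emph{monoidal equivalence} is a $\Qlcl$-linear triangulated equivalence with a monoidal structure compatible with the shifts. We do not ask it to preserve the braiding.

\subsection{Main goal}
We want to find the smallest pieces of $\D$, and to recover Lusztig's theory from them. To do so we replace minimal idempotents by minimal thick tensor ideals. For unipotent groups this changes nothing (Remark \ref{unip}). For reductive groups we will see that there is exactly one minimal ideal for each family. These ideals single out the complexes whose constituents are character sheaves. The growth of convolution powers on such complexes then determines the perverse $t$-structure. Once the $t$-structure is known, we can recover the maximal torus, the Weyl group and the roots.

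\subsection{Earlier work}
Character sheaves were characterized by means of the horocycle transform in \cite{MV}, \cite{Gi}. Bezrukavnikov, Finkelberg and Ostrik \cite{BFO} and Lusztig \cite{L15}, \cite{L16} attached a modular category to each family by truncating the convolution. These constructions take a Borel subgroup, the perverse $t$-structure and the cell filtration as given. The degree estimates of \S\ref{cellconv} are essentially due to these authors, and we include a proof of the form that we need.

In \S\ref{mellin} we use the Mellin transform of Gabber and Loeser \cite{GL}, which is also the key tool in \cite[\S7]{De13}. Other results of \cite{GL} were extended to reductive groups in \cite{BY}. The objects built in \S\ref{smallobj} are modelled on the projective-injective objects attached to cells in category $\mathcal O$ (see \cite{MS}). The use of tensor powers in \S\ref{pfmain1} is in the spirit of the nilpotence arguments of Hopkins and Neeman \cite{Ne}. To our knowledge, the theorems of \S\ref{results} are new.

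\section{Definitions and main results}

\subsection{Ideals}
\begin{defn}
An \emph{ideal} of $\D$ is a strictly full triangulated subcategory which is closed under direct summands and under convolution with all objects of $\D$. It is \emph{minimal} if it is nonzero and contains no other nonzero ideal. We write $\langle A\rangle$ for the ideal generated by $A$.
\end{defn}

\begin{rk}\label{unip}
This definition makes sense for any algebraic group. For a unipotent group, every nonzero object has nonzero convolution with some minimal idempotent $e$, and $e\DG$ is the derived category of a fusion category \cite{BD08}. Hence the minimal ideals are the categories $e\DG$, and they correspond to the $\mathbb{L}$-packets.
\end{rk}

\subsection{Averaging and induction functors}
For a closed subgroup $G_1\subset G$ we have the functor $\av_{G/G_1}:\D_{G_1}(G)\to\D$ of averaging with compact support (\cite[\S3]{De13}). Up to a shift it is left adjoint to the forgetful functor, and
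\[
A\ast\av_{G/G_1}(X)\cong\av_{G/G_1}(A\ast X)\quad\text{for }A\in\D.
\]
We put $\av=\av_{G/\{1\}}$. The stalk of $\av(X)$ at $1$ is $H^\bullet_c(G)\otimes X_1$.

Let $e_U$ be the dualizing complex of $U$, which is a closed idempotent in $\D_B(G)$. The horocycle transform $\HC(A):=e_U\ast A$ is a monoidal functor $\D\to e_U\D_B(G)$. Its right adjoint is $\CH:=\av_{G/B}$. For $K\in\D(T)$, with its trivial $T$-equivariant structure, and $A\in\D$, we put
\[
\ind K=\CH(e_U\ast K),\qquad \res A=\HC(A)|_T[-2\nu].
\]
These functors and their parabolic analogues are $t$-exact \cite{BY}, and $\res$ is left adjoint to $\ind$. The Springer sheaf $\ind\delta_1$ has $\delta_1$ as a direct summand.

\subsection{Character sheaves}
Let $\X(T)$ be the group of multiplicative local systems $\L_\chi$ on $T$. For $\chi\in\X(T)$, let $W_\chi$ be its stabilizer. Let $W^\circ_\chi\subset W_\chi$ be the Weyl group of the roots $\alpha$ for which $\alpha^{\vee*}\L_\chi$ is trivial. The perverse sheaf $I_\chi:=\ind(\L_\chi[r])$ is semisimple and depends only on the orbit $W\chi$, because the Grothendieck--Springer map is small.

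Let $\oo\subset\X(T)$ be a $W$-orbit. Let $\M_\oo\subset\D(G)$ consist of the complexes which are invariant under left and right translation by $U$, and whose restriction to each coset $\dot wT$ is an iterated extension of shifts of the $\L_\chi$, $\chi\in\oo$. Its simple perverse objects $IC_{w,\chi}$ are indexed by $W\times\oo$. The sheaf $IC_{w,\chi}$ is quasi-equivariant for $B$ on both sides, with left character $w\chi$ and right character $\chi$. Let $\Hh_\oo\subset\D_B(G)$ consist of the objects whose underlying complex lies in $\M_\oo$. Their constituents satisfy $w\chi=\chi$.

\begin{defn}
Put $\C_\oo=\{A\in\D\mid\HC(A)\in\Hh_\oo\}$ and $\CS=\bigoplus_\oo\C_\oo$. A \emph{character sheaf with parameter $\oo$} is a simple perverse sheaf in $\C_\oo$.
\end{defn}

We will see that $\CS$ consists of the complexes whose constituents are character sheaves.

\begin{rk}\label{infinite}
For parameters of finite order these are Lusztig's character sheaves (\cite{MV}, \cite{Gi}). Parameters of infinite order cannot be avoided. If $G$ is not semisimple, it carries multiplicative local systems of infinite order, and tensoring by one of them is a braided autoequivalence of $\D$. On the other hand, they bring nothing new. By Proposition \ref{levi}, every $\C_\oo$ is equivalent, compatibly with convolution and the $t$-structures, to the category attached to a parameter of finite order for a Levi subgroup.
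\end{rk}

\subsection{Cells and families}\label{cells}
Let $\oo=W\chi$ have finite order. For simple $X,Y\in\M_\oo$, let $X\ast^BY$ be their convolution over $B$, normalized to commute with duality. It is taken to be zero unless the right character of $X$ is the left character of $Y$. It is a semisimple complex. Its multiplicities are the structure constants of the Kazhdan--Lusztig basis of the monodromic Hecke algebra.

Let $\leq$ be the preorder on simple objects generated by the relations $Z\leq X$ and $Z\leq Y$, for $Z$ a constituent of $X\ast^BY$. Its equivalence classes are the \emph{cells}. They correspond to the $W_\chi$-orbits of two-sided cells of $W^\circ_\chi$, and each cell $c$ has an integer $a(c)\geq0$ attached to it. We use the following facts (\cite[Chs.~14, 15, 18]{L03}, \cite[\S34]{L05}, \cite{LY}).
\begin{itemize}
\item[(C1)] A simple object $Z\in c$ occurs in $X\ast^BY$ only in degrees between $-a(c)$ and $a(c)$. Its multiplicities in the two extreme degrees are equal. For $X,Y,Z\in c$ they are the structure constants of a ring with basis $\{t_X\}_{X\in c}$.
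\item[(C2)] For any $Y,Z\in c$ there are $X,X'\in c$ such that $t_Z$ occurs in $t_Xt_Yt_{X'}$.
\item[(C3)] The functor $\DD$ preserves each cell.
\end{itemize}

A character sheaf $L$ with parameter $\oo$ belongs to the \emph{family} $c$ if $c$ is the largest cell containing a constituent of $\HC(L)$. Such a cell exists (Lemma \ref{cellideals}). Every cell occurs in this way, and this is Lusztig's partition into families (\cite{L85}, \cite{L16}). For a downward closed set $\Sigma$ of cells, $\M_\Sigma$, $\Hh_\Sigma$ and $\C_\Sigma$ denote the categories of complexes whose constituents lie in cells, or families, belonging to $\Sigma$. In particular we have $\C_{\leq c}$ and $\C_{<c}$.

For parameters of infinite order, the families, their order and the function $a$ are defined by transport along Proposition \ref{levi}. The families are again indexed by the $W_\chi$-orbits of two-sided cells of $W_\chi^\circ$.

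\subsection{Main results}\label{results}
For a family $c$, we define
\[
\K_c:=\{M\in\C_{\leq c}\mid M\ast\C_{<c}=0\text{ and }\dim\End^\bullet(M)<\infty\}.
\]
In \S\ref{pfmain1} we will prove
\begin{thm}\label{main1}
\begin{itemize}
\item[(i)] The map $c\mapsto\K_c$ is a bijection from the set of all families of character sheaves on $G$ to the set of minimal ideals of $\D$.
\item[(ii)] Every nonzero ideal of $\D$ contains a minimal ideal.
\item[(iii)] The family $c$ consists of those constituents $L$ of objects of $\K_c$ for which $L\ast\K_c\neq0$.
\end{itemize}
\end{thm}

Using this, in \S\ref{pfmain2} we will prove
\begin{thm}\label{main2}
Let $A\in\D$.
\begin{itemize}
\item[(i)] We have $A\in\CS$ if and only if $\langle A\rangle$ contains only finitely many minimal ideals.
\item[(ii)] We have $A\in\pD^{\geq0}$ if and only if for all $M,M'\in\CS$ there is an integer $i_0$ such that
\[
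\Hom(M',A^{\ast n}\ast M[i])=0\quad\text{for all }n\geq1\text{ and }i<i_0 .
\]
\end{itemize}
\end{thm}

The conditions in this theorem mention only the triangulated and monoidal structures. So they define character sheaves intrinsically, and they answer the question of \cite{De13}:
\begin{cor}\label{maincor}
Let $G,G'$ be connected reductive groups over $\k$. Every monoidal equivalence $\Phi:\DG\to\D_{G'}(G')$ is $t$-exact. It induces a bijection between the character sheaves on $G$ and those on $G'$, and this bijection preserves the partition into families and the function $a$.
\end{cor}

In \S\ref{recover} we prove
\begin{thm}\label{main3}
There is a monoidal equivalence $\DG\cong\D_{G'}(G')$ if and only if there is a bijective isogeny $G\to G'$, that is, if and only if the perfectizations of $G$ and $G'$ are isomorphic.
\end{thm}

The same proof shows that the phenomenon of Remark \ref{infinite} does not occur for most semisimple groups.
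\begin{thm}\label{main4}
If $G$ is semisimple of rank at least $2$, then $\Phi$ takes character sheaves with parameter of finite order to character sheaves with parameter of finite order.
\end{thm}

\section{Analysis of the horocycle transform}
In this section and the next, parameters may have any order. For $X\in\D(G)$ and $w\in W$, put
\[
X_w:=e_U\ast\delta_{\dot w}\ast X\ast\delta_{\dot w^{-1}}\ast e_U[-2\ell(w)].
\]
The next two lemmas are well known (see \cite{MV}, \cite{Gi}).

\begin{lem}\label{hcch}
\begin{itemize}
\item[(i)] Every $A\in\D$ is a direct summand of $\CH(\HC(A))$.
\item[(ii)] For $X\in e_U\D_B(G)$, the complex underlying $\HC(\CH(X))$ is an iterated extension of the $X_w$, $w\in W$.
\end{itemize}
\end{lem}
\begin{proof}
We have $\CH(\HC(A))\cong A\ast\ind\delta_1$, which gives (i). For (ii), stratify $G/B$ by Schubert cells. The cell $w$ contributes to $\CH(X)$ the average of $\delta_{\dot w}\ast X\ast\delta_{\dot w^{-1}}$ over $U/(U\cap{}^wU)$. After convolving on the left with $e_U$, conjugation by $U$ becomes right translation by $U$, and we obtain $X_w$.
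\end{proof}

\begin{lem}\label{blocks}
The category $\C_\oo$ is an ideal, and it is the thick subcategory generated by $\CH(\Hh_\oo)$. It is stable under $\DD$ and contains $\av(\M_\oo)$. If $\oo\neq\oo'$, then $\C_\oo\ast\C_{\oo'}=0$ and $\Hom^\bullet(\C_\oo,\C_{\oo'})=0$.
\end{lem}
\begin{proof}
The category $\M_\oo$ is stable under convolution, on either side, with any $U$-bi-invariant complex. So $\C_\oo$ is an ideal, and Lemma \ref{hcch} gives its generators. We have $\DD\CH(X)\cong\CH(\DD X)[2\nu]$. We also have $\av=\CH\circ\av_{B/\{1\}}$, and $\av_{B/\{1\}}$ takes a simple object of $\M_\oo$ to a sum of shifts of itself or to zero, once the equivariant structure is forgotten. Finally, $\M_\oo\ast\M_{\oo'}=0$ and $\HC$ is conservative, so $\C_\oo\ast\C_{\oo'}=0$. The last assertion follows from (\ref{adj}).
\end{proof}

\section{The Mellin transform and reductive groups}\label{mellin}
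We recall two results from \cite[\S3]{GL}; see also \cite[\S7]{De13}.
\begin{itemize}
\item[(G1)] There is a conservative triangulated functor $\mathfrak M_!$ from $\D(T)$ to coherent complexes on a disjoint union of noetherian Jacobson schemes whose set of closed points is $\X(T)$. The derived fiber of $\mathfrak M_!(K)$ at $\chi$ is $H^\bullet_c(T,K\otimes\L_\chi)$. The object $\mathfrak M_!(\L_\chi^{-1}[2r])$ is the skyscraper sheaf at $\chi$.
\item[(G2)] If $K$ is a nonzero perverse sheaf on $T$, then $H^0_c(T,K\otimes\L_\chi)\neq0$ for some $\chi$.
\end{itemize}
Statement (G2) is Verdier dual to the fact that the Mellin transform without supports is $t$-exact and conservative (\cite[\S3.4]{GL}).

\begin{lem}\label{relative}
Let $V$ be a variety, $\pi:V\times T\to V$ the projection, and $\F\in\D(V\times T)$. If $\pi_!(\F\otimes\L_\chi)$ lies in degrees $\geq0$ for every $\chi$, then so does $\F$.
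\end{lem}
\begin{proof}
The functor $\pi_!$ is left $t$-exact. So it suffices to show that for a nonzero perverse $\F$ we have $\pH^0\pi_!(\F\otimes\L_\chi)\neq0$ for some $\chi$. Let $\bar\eta$ be a geometric generic point of a component of the closure of $\pi(\operatorname{supp}\F)$, and let $e$ be the dimension of this component. Then $\F|_{\bar\eta\times T}[-e]$ is a nonzero perverse sheaf on $T_{\bar\eta}$. By (G2), the stalk of some $\pi_!(\F\otimes\L_\chi)$ at $\bar\eta$ is nonzero in ordinary degree $-e$. Hence its $\pH^0$ is nonzero.
\end{proof}

\begin{lem}\label{finitesupp}
Let $K\in\D(T)$. If $K\ast\L_\chi=0$ for all but finitely many $\chi$, then $K$ is an iterated extension of shifts of multiplicative local systems.
\end{lem}
\begin{proof}
We have $K\ast\L_\chi\cong H^\bullet_c(T,K\otimes\L_\chi^{-1})\otimes\L_\chi$. So the cohomology of $\mathfrak M_!(K)$ has finite total length, and we use induction on this length. If it is zero, then $K=0$. Otherwise let $j$ be the top nonzero degree, and let $\chi$ lie in the support of the cohomology in that degree. The fiber of this cohomology sheaf at $\chi$ is $H^j_c(T,K\otimes\L_\chi)$. By duality, a nonzero linear form on it defines a morphism $K\to\L_\chi^{-1}[2r-j]$. The Mellin transform of this morphism is surjective in degree $j$. Hence the induction hypothesis applies to its cone.
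\end{proof}

\begin{prop}\label{detect}
Let $A\in\D$.
\begin{itemize}
\item[(i)] If $A\ast I_\chi\in\pD^{\geq0}$ for every $\chi$, then $A\in\pD^{\geq0}$. In particular, if $A\neq0$ then $A\ast I_\chi\neq0$ for some $\chi$.
\item[(ii)] If $A\ast\C_\oo=0$ for all but finitely many $\oo$, then $A\in\CS$.
\end{itemize}
\end{prop}
\begin{proof}
(i) Let $\mathcal S\in\D(G\times T)$ be the pushforward of $\Qlcl[\dim G]$ from the Grothendieck--Springer space. Let $\F=A\ast\mathcal S$, the convolution being taken in the first variable. Then
\[
\pi_!(\F\otimes\L_\chi)\cong A\ast I_\chi,\qquad \F|_{G\times\{1\}}[-r]\cong A\ast\ind\delta_1 .
\]
By Lemma \ref{relative}, $\F$ lies in degrees $\geq0$. The subvariety $G\times\{1\}$ is cut out by $r$ equations, so restriction to it lowers degrees by at most $r$. Hence $A\ast\ind\delta_1$ lies in degrees $\geq0$, and so does its summand $A$. The last assertion follows by applying this to all shifts of $A$.

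(ii) Suppose that $A\ast\C_\oo=0$, and let $\chi\in\oo$. Put $Y=\HC(A)\ast\L_\chi\in\M_\oo$. By Lemma \ref{blocks},
\[
\av(Y\ast\DD Y)\cong A\ast\av(e_U\ast\L_\chi\ast\DD Y)=0 .
\]
So the stalk of $Y\ast\DD Y$ at $1$ vanishes. By (\ref{adj}) this stalk is dual to $\End^\bullet(Y)$, and hence $Y=0$. Thus Lemma \ref{finitesupp} applies to the restriction of $\HC(A)$ to each coset $\dot wT$. It shows that $\HC(A)\in\bigoplus_\oo\Hh_\oo$. Now use Lemmas \ref{hcch}(i) and \ref{blocks}.
\end{proof}

\section{Analysis of convolution within a family}\label{cellconv}
In this section $\oo$ has finite order. We fix a cell $c$ and put
\[
a=a(c),\qquad b=2a+r,\qquad \overline\M=\M_{\leq c}/\M_{<c},\qquad \Qc=\C_{\leq c}/\C_{<c}.
\]
We will often use the following remark. Suppose that a triangulated functor takes objects of the heart to complexes in degrees $[m,m']$. Then its $\pH^m$ is left exact and its $\pH^{m'}$ is right exact.

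\subsection{The cell filtration}
\begin{lem}\label{hecke}
\begin{itemize}
\item[(i)] Each $\M_\Sigma$ is stable under convolution, on either side, with any $U$-bi-invariant complex.
\item[(ii)] If $X,Y\in\overline\M$ lie in degree $0$, then $X\ast Y\in\overline\M$ lies in degrees $[\nu-a,\ \nu+r+a]$. If $X,Y$ are simple, its cohomology in each of the two extreme degrees is semisimple with class $t_Xt_Y$.
\item[(iii)] If $X\in\overline\M$ lies in degree $0$, then $X_w\in\overline\M$ lies in degrees $\leq2a$.
\end{itemize}
\end{lem}
\begin{proof}
Let $X,Y$ be simple. Factor the multiplication through the $B$-torsor $G\times G\to G\times^BG$. This shows that $X\ast Y$ is an iterated extension of the complexes
\[
H^i_c(B)\otimes(X\ast^BY)[\dim B-i].
\]
Here $i-\dim B$ runs through $[\nu,\nu+r]$, and $H^i_c(B)$ has dimension one at both ends. So (ii) follows from (C1), and (i) holds for convolution with objects of $\M_\oo$.

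Let $F$ be any $U$-bi-invariant complex, and let $Y$ be simple with left character $\chi$. Then $Y$ is a summand of a shift of $\L_\chi\ast Y$, and $F\ast\L_\chi\in\M_\oo$. This proves (i) on one side, and the other side is similar.

For simple $X$ we have $e_U\ast\delta_{\dot w}\ast X[-\ell(w)]\cong\Delta\ast^BX$, where $\Delta$ is a standard perverse sheaf on $B\dot wB$. Applying (C1) to the constituents of $\Delta$, we see that this operation raises degrees in $\overline\M$ by at most $a$. The same holds on the right, which gives (iii).
\end{proof}

\begin{lem}\label{cellideals}
Every character sheaf with parameter $\oo$ belongs to a family, and there are finitely many such sheaves. We have $\C_\Sigma=\{A\in\C_\oo\mid\HC(A)\in\Hh_\Sigma\}$. This category is an ideal, it is stable under $\DD$, and it contains $\CH(\Hh_\Sigma)$.
\end{lem}
\begin{proof}
Let $\C'_\Sigma=\{A\in\C_\oo\mid\HC(A)\in\Hh_\Sigma\}$. By Lemmas \ref{hcch} and \ref{hecke}(i), it is an ideal, and it is the thick subcategory generated by the $\CH(X)$ with $X\in\Hh_\Sigma$ simple. By (C3) it is stable under $\DD$. Each such $\CH(X)$ is semisimple by the decomposition theorem. Hence $\C'_\Sigma$ contains all constituents of its objects, and these are finite in number.

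By Lemma \ref{hcch}(i), a character sheaf $L$ is, up to shift, a summand of $\CH(X)$ for some constituent $X$ of $\HC(L)$. If $X\in c'$, then $L\in\C'_{\leq c'}$. So $c'$ is the largest cell occurring in $\HC(L)$. The equality $\C_\Sigma=\C'_\Sigma$ follows.
\end{proof}

\subsection{Degree estimates}
\begin{prop}\label{hcdegree}
If $L$ is in the family $c$, then the image of $\HC(L)$ in $\overline\M$ is nonzero and lies in degree $a-\nu$.
\end{prop}
\begin{proof}
It is nonzero by definition. Let $m$ be its lowest degree, and let $Z$ be a simple subobject of its cohomology in that degree. By (C2) there is $X\in c$ with $t_Xt_Z\neq0$. By Lemma \ref{hecke}(ii), $X\ast\HC(L)$ has nonzero cohomology in degree $m+\nu-a$. But $X\ast\HC(L)\cong X\ast L$ lies in degrees $\geq0$ by (\ref{artin}). Hence $m\geq a-\nu$.

Now let $X\in\Hh_{\leq c}$ be a simple object in $c$, and let $L'[-j]$ be a summand of $\CH(X)$ with $L'$ in the family $c$. Then $\HC(L')[-j]$ is a summand of $\HC(\CH(X))$. By Lemmas \ref{hcch}(ii) and \ref{hecke}(iii) and the previous paragraph, $a-\nu+j\leq2a$. The complex $\CH(X)[\nu]$ is the direct image of a simple perverse sheaf under the projective map $G\times^BG\to G$. By relative hard Lefschetz \cite{BBD}, we may therefore replace $j$ by $2\nu-j$ in this inequality. Thus the image of $\CH(X)$ in $\Qc$ lies in degrees $\geq\nu-a$.

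Finally, let $m'$ be the highest degree of $\HC(L)$ in $\Hh_{\leq c}/\Hh_{<c}$. In this quotient there is a nonzero morphism $\HC(L)\to X[-m']$ with $X\in c$ simple. The adjunction between $\HC$ and $\CH$ passes to the quotients, so there is a nonzero morphism $L\to\CH(X)[-m']$ in $\Qc$. Hence $\nu-a+m'\leq0$.
\end{proof}

\begin{prop}\label{amplitude}
If $L,L'$ are in the family $c$, then the image of $L\ast L'$ in $\Qc$ lies in degrees $[0,b]$, and it has nonzero cohomology in both degrees $0$ and $b$.
\end{prop}
\begin{proof}
For $Z\in\overline\M$ we have $L\ast Z\cong\HC(L)\ast Z$. By Proposition \ref{hcdegree} and Lemma \ref{hecke}(ii), if $Z$ lies in degree $0$ then $L\ast Z$ lies in degrees $[0,b]$. We claim that $\pH^b(L\ast Z')\neq0$ in $\overline\M$ for every simple $Z'\in c$.

Let $Y$ be a simple quotient of $\HC(L)[a-\nu]$ in the heart of $\overline\M$. Choose $Z\in c$ with $t_Yt_Z\neq0$. Then $\pH^b(L\ast Z)\neq0$ by right exactness. Given $Z'$, choose $X,X'\in c$ such that $t_Z$ occurs in $t_Xt_{Z'}t_{X'}$. Put $d=2(\nu+r+a)$. Then $X\ast Z'\ast X'$ lies in degrees $\leq d$, and $Z$ is a quotient of its cohomology in degree $d$. Hence
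\[
L\ast X\ast Z'\ast X'\cong X\ast(L\ast Z')\ast X'
\]
is nonzero in degree $b+d$. This forces $\pH^b(L\ast Z')\neq0$, as claimed. The same argument with subobjects and lowest degrees gives $\pH^0(L\ast Z')\neq0$.

By Proposition \ref{hcdegree}, the functor $\HC[a-\nu]:\Qc\to\overline\M$ is $t$-exact and conservative. Since $\HC(L\ast L')\cong L\ast\HC(L')$, the proposition follows.
\end{proof}

\section{Minimal ideals}
We keep the notation of \S\ref{cellconv}. In particular, $\oo$ has finite order until the end of the proof of Proposition \ref{minimal}.

Call $M\in\D$ \emph{perfect} if $\End^\bullet(M)$ is finite dimensional. Equivalently, the elements of $\Lambda$ of positive degree act nilpotently on $M$. Equivalently again, $\Hom^\bullet(M,A)$ is finite dimensional for all $A\in\D$. The perfect objects form an ideal, so $\K_c$ is an ideal. By adjunction, every object $\av(X)$ is perfect. By (\ref{adj}) and Lemma \ref{cellideals} we have $\Hom^\bullet(\K_c,\C_{<c})=0$. Hence
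\begin{equation}\label{ff}
\Hom_{\Qc}(M,A)=\Hom_{\D}(M,A)\quad\text{for }M\in\K_c,\ A\in\C_{\leq c}.
\end{equation}
In particular, $\K_c\to\Qc$ is fully faithful.

\subsection{Construction of objects of $\K_c$}\label{smallobj}
\begin{lem}\label{projective}
For each simple $Z\in\M_\oo$ there is $P_Z\in\M_\oo$ with the following property: for $X\in\M_\oo$, we have $\Hom^\bullet(P_Z,X)\neq0$ if and only if $Z$ is a constituent of $X$.
\end{lem}
\begin{proof}
Let $\chi$ be the right character of $Z$. Consider the category of left $U$-invariant, right $(B,\L_\chi)$-equivariant complexes on $G$. These are twisted complexes on $G/B$, constructible for a stratification by affine spaces. As in \cite[\S\S3.2, 3.3]{BGS}, the heart of this category has enough projectives, and the category is the bounded derived category of its heart. Let $P_Z$ be the complex underlying the projective cover of $Z$.

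Let $Z'$ be simple. If its right character is not $\chi$, then $\Hom^\bullet(P_Z,Z')=0$. Otherwise this space is computed by a spectral sequence starting from the tensor product of $H^\bullet(B)$ with the equivariant $\Hom^\bullet$. So it vanishes for $Z'\neq Z$, and it is nonzero in degree $0$ for $Z'=Z$. Now let $i$ be the lowest degree in which $Z$ occurs in $X$. Then $\Hom(P_Z,X[i])=\Hom(P_Z,\pH^iX)$. This is nonzero, as one sees from the first occurrence of $Z$ in a composition series of $\pH^iX$.
\end{proof}

\begin{prop}\label{meets}
Let $M\in\C_\oo$, and suppose that $c$ is maximal among the families of its constituents. Then $\langle M\rangle\cap\K_c\neq0$. In particular, $\K_c\neq0$.
\end{prop}
\begin{proof}
Put $P=\bigoplus_{Z\in c}P_Z$ and $N=\av(P)$. Then $N$ is perfect, and $N\ast A\cong\av(P\ast\HC(A))$ for $A\in\D$. Let $\Sigma$ be the set of cells $c'$ with $c'\not\geq c$. For $X\in\M_\Sigma$ and $X'\in\M_\oo$, we have $[X,X']\in\M_\Sigma$. Hence
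\[
\Hom^\bullet(P\ast X,X')=\Hom^\bullet(P,[X,X'])=0 .
\]
Taking $X'=P\ast X$, we see that $P\ast\M_\Sigma=0$. Therefore $N\ast\C_\Sigma=0$.

Every constituent of $M$ lies in the family $c$ or in $\C_\Sigma$, and $\C_{<c}\subset\C_\Sigma$. It follows that $N\ast M\in\K_c$. By Lemma \ref{cellideals} and the maximality of $c$, the complex $\HC(M)$ has a constituent in $c$. By (C3), so does its dual. Hence
\[
\Hom^\bullet(P\ast\HC(M),\delta_1)=\Hom^\bullet(P,\DD\HC(M))\neq0 .
\]
So the stalk of $P\ast\HC(M)$ at $1$ is nonzero, and then so is the stalk of $N\ast M$.
\end{proof}

\subsection{An approximate unit}
The ideal $\C_{<c}$ is stable under $\DD$. So the quotient $\D/\C_{<c}$, which contains $\Qc$, inherits the convolution, the adjunction (\ref{adj}) and the $t$-structure. In this subsection all morphisms are taken in this quotient. For simple $L,L'\in\Qc$, Proposition \ref{amplitude} shows that
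\begin{equation}\label{inthom}
[L,L']\ \text{ lies in degrees }[-b,0],\quad\text{and }\ \pH^{-b}[L,L']\neq0 .
\end{equation}

\begin{lem}\label{unit}
There are a simple object $L_0\in\Qc$ and a morphism $u:\delta_1\to L_0[b]$ such that $u\ast L:L\to L_0[b]\ast L$ is a split monomorphism for every simple $L\in\Qc$.
\end{lem}
\begin{proof}
Let $j$ be the least integer for which there is a nonzero morphism $u:\delta_1\to L_0[j]$ with $L_0\in\Qc$ simple. We have $j\geq0$ because $\delta_1$ is perverse. The identity of a simple object $L$ gives a nonzero morphism $\delta_1\to[L,L]$, so $j$ exists and $j\leq b$ by (\ref{inthom}). By the choice of $j$ we have $\Hom(\delta_1,\Qc^{>-j})=0$.

Let $L$ be simple and $Y\in\Qc^{\geq b-j}$. We claim that composition with $u\ast L$ is injective:
\begin{equation}\label{inj}
\Hom(L_0[j]\ast L,Y)\hookrightarrow\Hom(L,Y).
\end{equation}
Indeed, a nonzero element of the left side corresponds to a nonzero morphism $f:L_0[j]\to[L,Y]$. The target of $f$ lies in $\Qc^{\geq-j}$ by (\ref{inthom}). Since $L_0$ is simple, $f$ is injective on $\pH^{-j}$, so its cone $C$ also lies in $\Qc^{\geq-j}$. If $fu=0$, then $u$ factors through $C[-1]\in\Qc^{>-j}$, and hence $u=0$. This contradiction proves the claim.

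Let $E=\pH^b(L_0\ast L)$, which is nonzero by Proposition \ref{amplitude}. Apply (\ref{inj}) to the truncation morphism $L_0[j]\ast L\to E[j-b]$. We get a nonzero morphism $L\to E[j-b]$. As $j\leq b$, this forces $j=b$. Applying (\ref{inj}) to the cokernel of $L\to E$, we see that this cokernel is zero. Since $L$ is simple, the composition $L\to L_0[b]\ast L\to E$ is an isomorphism.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}\label{pfmain1}
\begin{prop}\label{minimal}
The ideal $\K_c$ is minimal.
\end{prop}
\begin{proof}
Let $\I\subset\K_c$ be a nonzero ideal. By (\ref{ff}) we may regard it as a full triangulated subcategory of $\Qc$. We write $A\star A':=A\ast A'[b]$. This operation is right $t$-exact on $\Qc$.

We first approximate $L_0$ by an object of $\I$. Choose $M\in\I$ whose highest degree in $\Qc$ is $0$, and a simple quotient $L_1$ of $\pH^0M$. By (\ref{inthom}) there are a simple object $L_2$ and a nonzero morphism $L_2[b]\to[L_1,L_0]$. This gives a nonzero morphism $L_2\star L_1\to L_0$. Put $M_0=L_2\star M\in\I$. Then $M_0\in\Qc^{\leq0}$, and the composition $M_0\to L_2\star L_1\to L_0$ is surjective on $\pH^0$. So there is a distinguished triangle in $\Qc$
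\begin{equation}\label{triangle}
M_0\longrightarrow L_0\xrightarrow{\ g\ }C\longrightarrow M_0[1],\qquad\text{with }C\in\Qc^{\leq-1}.
\end{equation}

Now let $N\in\K_c$, and let $L$ be in the family $c$. For $n\geq1$ consider the morphisms
\[
L\ast N\xrightarrow{\ s_n\ }L_0^{\star n}\star L\ast N\xrightarrow{\ g_n\ }C^{\star n}\star L\ast N .
\]
Here $s_n$ is the split monomorphism obtained by iterating Lemma \ref{unit}, and $g_n$ is induced by $g^{\star n}$. By (\ref{triangle}), the cone of $g_n$ lies in $\I$.

The last object lies in degrees $\leq n_0-n$, where $n_0$ does not depend on $n$. The object $L\ast N$ is perfect and $\Qc$ has finitely many simple objects. So by (\ref{ff}) we have $g_ns_n=0$ for large $n$. Then $s_n$ factors through a shift of the cone of $g_n$. Hence $L\ast N$ is a direct summand, in $\Qc$, of an object of $\I$. By (\ref{ff}) the same is true in $\D$, and so $L\ast N\in\I$.

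Since $\C_{<c}\ast N=0$, it follows that $\C_{\leq c}\ast N\subset\I$. Finally, (\ref{adj}) gives a factorization
\begin{equation}\label{retract}
N\longrightarrow[N,N]\ast N\longrightarrow N
\end{equation}
of the identity, and $[N,N]\in\C_{\leq c}$. Therefore $N\in\I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
The factorization (\ref{retract}) exists for every $N\in\C_\oo$, with $[N,N]\in\C_\oo$. Hence a thick subcategory of $\C_\oo$ is an ideal of $\D$ as soon as it is stable under convolution with $\C_\oo$. By Proposition \ref{levi}, Propositions \ref{amplitude}, \ref{meets} and \ref{minimal} therefore hold for all parameters, and it suffices to check (iii) for parameters of finite order.

Let $\I$ be a nonzero ideal. By Proposition \ref{detect}(i) it contains a nonzero object of some $\C_\oo$. By Propositions \ref{meets} and \ref{minimal} it contains some $\K_c$. This proves (ii) and shows that the $\K_c$ are all the minimal ideals. A nonzero object of $\K_c$ lies in $\C_{\leq c}$ but not in $\C_{<c}$, so $\K_c$ determines $c$. This proves (i).

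A constituent of an object of $\K_c$ which is not in the family $c$ lies in $\C_{<c}$, and so it annihilates $\K_c$. Conversely, let $L$ be in the family $c$, and let $M_0\in\K_c$ be as in (\ref{triangle}). Then $\pH^0(M_0\star L)$ surjects onto $\pH^0(L_0\star L)\cong L$ in $\Qc$. So $M_0\ast L$ is a nonzero object of $\K_c$ which has $L$ as a constituent. This proves (iii).
\end{proof}

\section{Character sheaves in terms of convolution}\label{pfmain2}
\begin{lem}\label{nonil}
If $M\in\C_\oo$ is nonzero with lowest degree $m$, then $M^{\ast n}$ has lowest degree $nm$.
\end{lem}
\begin{proof}
By (\ref{artin}), $M^{\ast n}$ lies in degrees $\geq nm$. Let $L$ be a simple subobject of $\pH^mM$, and let $c$ be its family. By left exactness, $\pH^{nm}(M^{\ast n})$ contains $\pH^0(L^{\ast n})$. By Proposition \ref{amplitude}, left exactness and induction on $n$, the latter is nonzero even modulo $\C_{<c}$.
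\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
(i) If $A\in\CS$, then $\langle A\rangle$ lies in a finite sum of categories $\C_\oo$. Each of these contains finitely many minimal ideals. Conversely, whenever $A\ast\C_\oo\neq0$, Theorem \ref{main1}(ii) gives a minimal ideal contained in $\langle A\rangle\cap\C_\oo$. So if $\langle A\rangle$ contains finitely many minimal ideals, then $A\in\CS$ by Proposition \ref{detect}(ii).

(ii) If $A\in\pD^{\geq0}$, then by (\ref{artin}) the complexes $A^{\ast n}\ast M$ are bounded below uniformly in $n$. So the condition holds.

Conversely, assume the condition, and suppose that $A\notin\pD^{\geq0}$. By Proposition \ref{detect}(i), some $A\ast I_\chi$ has lowest degree $m<0$. Let $S$ be the direct sum of the character sheaves with parameter $W\chi$. The lowest cohomology of any nonzero object of $\C_{W\chi}$ receives a nonzero morphism from $S$. So the condition for $M=M'=S$ shows that $A^{\ast n}\ast S\in\pD^{\geq i_0}$ for all $n$. The complex $I_\chi^{\ast n}$ lies in $\C_{W\chi}\cap\pD^{\geq0}$. Hence
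\[
(A\ast I_\chi)^{\ast n}\cong A^{\ast n}\ast I_\chi^{\ast n}\in\pD^{\geq i_0}\quad\text{for all }n.
\]
This contradicts Lemma \ref{nonil}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
By Theorem \ref{main2}, $\Phi$ preserves $\CS$ and $\pD^{\geq0}$. So it is $t$-exact and preserves the character sheaves. It preserves the families by Theorem \ref{main1}(iii). For $L$ in the family $c$, Proposition \ref{amplitude} shows that $2a(c)+r$ is the highest degree in which $L\ast L$ has a constituent in $c$. Since $r$ is the Krull dimension of $\End^\bullet(\delta_1)$, the function $a$ is preserved.
\end{proof}

\section{Recovering the group}\label{recover}
In this section we prove Theorems \ref{main3} and \ref{main4}. We fix a monoidal equivalence $\Phi:\DG\to\D_{G'}(G')$, and we mark the data attached to $G'$ with a prime.

\subsection{Localization}
Let $\Omega$ be an algebraic closure of the fraction field of $\Lambda$, and let $\Gamma$ be its Galois group over that field. Consider the category with the same objects as $\D$ and with morphisms $\Hom^{\rm even}(A,A')\otimes_\Lambda\Omega$. Let $\D_\Omega$ be its idempotent completion. This is a monoidal Krull--Schmidt category with a shift functor and an action of $\Gamma$. Its construction uses only the monoidal triangulated category $\D$.

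Choose an embedding over $\Lambda$ of $\Lambda_T:=H^\bullet(BT)$ into $\Omega$. Since $\Lambda=\Lambda_T^W$, it defines a surjection $\Gamma\to W$.

\begin{lem}\label{localize}
There is a monoidal functor $K\mapsto K_\Omega$ from $\D(T)$ to $\D_\Omega$ with the following properties.
\begin{itemize}
\item[(a)] $\Hom(K_\Omega,K'_\Omega[j])=\bigoplus_{i\equiv j\ ({\rm mod}\ 2)}\Hom(K,K'[i])\otimes\Omega$.
\item[(b)] In $\D_\Omega$ we have $A\cong(\res A)_\Omega$ for perverse $A\in\D$, and $\ind K\cong\bigoplus_{w\in W}(wK)_\Omega$.
\item[(c)] If $\sigma\in\Gamma$ has image $w\in W$, then $\sigma(K_\Omega)\cong(wK)_\Omega$.
\end{itemize}
\end{lem}
\begin{proof}
For $A,A'\in\D$, the space $\Hom^\bullet$ in $\D_T(G)$ equals $\Lambda_T\otimes_\Lambda\Hom^\bullet_{\D}(A,A')$. The normalizer of $T$ acts on it through the first factor. Hence $\D_\Omega$ is a full monoidal subcategory of the category $\D_T(G)_\Omega$, which is defined in the same way using $\Lambda_T$. Let $K_\Omega$ be the image in $\D_T(G)_\Omega$ of $K$, with its trivial equivariant structure. Then (a) is clear.

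By the localization theorem, a $T$-equivariant complex on a variety without fixed points is killed by a nonzero element of $\Lambda_T$. So in $\D_T(G)_\Omega$ every object is isomorphic to its restriction to $G^T=T$, and $\delta_1\to e_U$ is an isomorphism. Thus $A\cong\res A$. If $A$ is perverse then so is $\res A$, and its equivariant structure is then the trivial one. Restriction to the fixed points of $T$ on $G/B$ gives the formula for $\ind K$. This proves (b) and shows that $K_\Omega$ lies in $\D_\Omega$. Finally, the action of $\sigma$ extends to $\D_T(G)_\Omega$ as conjugation by $\dot w$ combined with $\sigma$ on scalars, which gives (c).
\end{proof}

\subsection{The maximal torus}
By (a), an indecomposable perverse sheaf on $T$ stays indecomposable in $\D_\Omega$, and non-isomorphic ones stay non-isomorphic. Indeed, the morphisms of positive degree form a nilpotent ideal. By (b), the objects so obtained are exactly the indecomposable summands of perverse objects of $\D$.

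Use $\Phi$ to identify $\Lambda$ with $\Lambda'$, and hence $\Omega$ with $\Omega'$. Since $\Phi$ is $t$-exact, it induces a $\Gamma$-equivariant bijection $K\mapsto K^\Phi$ between the isomorphism classes of indecomposable perverse sheaves on $T$ and on $T'$.

\begin{lem}\label{torus}
There are a group isomorphism $\phi:T(\k)\to T'(\k)$ and a bijection $\beta:\X(T)\to\X(T')$ such that
\[
\delta_t^\Phi=\delta_{\phi(t)},\qquad \L_\chi[r]^\Phi=\L_{\beta(\chi)}[r].
\]
Both are equivariant for one and the same isomorphism $W\cong W'$. The map $\phi$ takes subtori to subtori of the same dimension. The functor $\Phi$ takes character sheaves with parameter $W\chi$ to character sheaves with parameter $W'\beta(\chi)$.
\end{lem}
\begin{proof}
We claim that the $\delta_t$ are the only indecomposable perverse sheaves $K$ on $T$ without self-extensions of odd degree. Suppose that the support of $K$ has a component of positive dimension. On some smooth open subset $V$ of this component, $K$ is a shifted local system of rank $n>0$. Choose a character $f$ of $T$ which is not constant on $V$. Its Kummer class in $H^1(T,\Qlcl)$ defines a morphism $K\to K[1]$. The trace of this morphism on $V$ is $n$ times the Kummer class of $f|_V$. This is nonzero, because $f$ has a zero or a pole on a normal compactification of $V$. The claim follows.

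By (a) we obtain a bijection $\phi$. It is a homomorphism because $\delta_s\ast\delta_t=\delta_{st}$. By (c), the images of $\Gamma$ in the automorphism groups of $T(\k)$ and $T'(\k)$ are $W$ and $W'$. This gives the isomorphism $W\cong W'$. In particular $r=r'$, as one sees from the $l$-torsion.

The stalk of $K$ at $t$ is nonzero if and only if $\Hom^\bullet(K,\delta_t)\neq0$. So $\phi$ matches the points where $K$ and $K^\Phi$ have nonzero stalks. Apply this to the constant perverse sheaf on a subtorus $S$. We find that $\phi(S(\k))$ is a constructible subgroup, so it is closed. It is divisible, so it is a subtorus, and its $l$-torsion shows that it has dimension $\dim S$.

Let $L$ be a character sheaf with $\res L\neq0$. Then $\res L$ has a quotient $\L_\chi[r]$, so $L$ is a summand of $I_\chi$ by adjunction. By (b), $\res L$ is then a direct sum of sheaves $\L_{w\chi}[r]$. Thus the objects $(\L_\chi[r])_\Omega$ are exactly the indecomposable summands of character sheaves in $\D_\Omega$. Moreover, the character sheaves containing $(\L_\chi[r])_\Omega$ are exactly the summands of $I_\chi$. This defines $\beta$, which is equivariant by (c). It also shows that $\Phi(I_\chi)$ and $I_{\beta(\chi)}$ have the same simple summands. Finally, by Lemma \ref{blocks} and Proposition \ref{detect}(i), a character sheaf $L$ has parameter $W\chi$ if and only if $L\ast I_\chi\neq0$.
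\end{proof}

Let $Y$ and $Y'$ be the cocharacter lattices of $T$ and $T'$.

\begin{lem}\label{lattice}
There is a $W$-equivariant isomorphism $\psi:Y[1/p]\to Y'[1/p]$. If $v\in Y$ is primitive, then $\phi$ takes the subtorus with direction $v$ to the subtorus with direction $\psi(v)$.
\end{lem}
\begin{proof}
Let $R=\prod_{q\neq p}\Z_q$. On torsion points, $\phi$ induces a $W$-equivariant isomorphism $\hat\phi:Y\otimes R\to Y'\otimes R$. By Lemma \ref{torus}, $\hat\phi$ takes each primitive vector of $Y$ to the product of a unit of $R$ and a primitive vector of $Y'$.

Let $v_1,\dots,v_r$ be a basis of $Y$, and write $\hat\phi(v_i)=u_iv_i'$ in this way. The $v_i'$ form a basis of $Y'\otimes R$, and hence of $Y'[1/p]$. For $i\neq1$, the vector $\hat\phi(v_1+v_i)=u_1v_1'+u_iv_i'$ is again a unit times a rational vector. Hence $u_i/u_1\in\Q\cap R^\times=\pm p^\Z$. So we may take $\psi=u_1^{-1}\hat\phi$.
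\end{proof}

\subsection{Proof of Theorem \ref{main3}}
A bijective isogeny is a universal homeomorphism, so it induces a monoidal equivalence. We prove the converse.

The map $\psi$ conjugates reflections to reflections. So for each root $\alpha$ of $G$ there are a root $\alpha'$ of $G'$ and a positive rational number $q_\alpha$ such that
\[
\psi(\alpha^\vee)=q_\alpha\,\alpha'^\vee,\qquad \alpha'\circ\psi=q_\alpha\,\alpha .
\]
The map $\alpha\mapsto\alpha'$ is a bijection. We claim that each $q_\alpha$ is a power of $p$.

Write $\alpha^\vee$ as $m$ times a primitive vector and $\alpha$ as $n$ times a primitive vector, so that $mn$ divides $2$. Define $m',n'$ similarly for $\alpha'$. Then $q_\alpha$ lies in both $p^\Z\,m/m'$ and $p^\Z\,n'/n$. Suppose that it is not a power of $p$. Then $p\neq2$, and after possibly exchanging $G$ and $G'$ we have $(m,n)=(2,1)$ and $(m',n')=(1,2)$.

Consider the $\chi'\in\X(T')$ for which $\alpha'^{\vee*}\L_{\chi'}$ has order exactly $2$. Since $m'=1$, they exist, and they form a coset of the kernel of $\alpha'^{\vee*}$. Since $n'=2$, they are all fixed by $s_{\alpha'}$. For $w\neq1,s_{\alpha'}$, the fixed points of $w$ have infinite index in that kernel. A group is not a finite union of cosets of subgroups of infinite index. So we can choose $\chi'$ with stabilizer $\{1,s_{\alpha'}\}$. Its group $W'^\circ_{\chi'}$ is trivial, so there is exactly one family with parameter $W'\chi'$.

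Now $\chi=\beta^{-1}(\chi')$ has stabilizer $\{1,s_\alpha\}$. Since $\alpha$ is primitive, the equality $s_\alpha\chi=\chi$ forces $\alpha^{\vee*}\L_\chi$ to be trivial. So $W^\circ_\chi$ has order $2$, and there are two families with parameter $W\chi$. This contradicts Corollary \ref{maincor} and Lemma \ref{torus}, and the claim is proved.

After multiplying $\psi$ by a power of $p$, we may assume that $\psi(Y)\subset Y'$ and that all $q_\alpha$ are integers. Then $\psi$ is a $p$-morphism of root data. By the isogeny theorem \cite[9.6.5]{Sp} it comes from an isogeny $G\to G'$. Since $Y'/\psi(Y)$ is a $p$-group, this isogeny is bijective.\qed

\subsection{Proof of Theorem \ref{main4}}
We regard $\chi\in\X(T)$ as a homomorphism from $Y[1/p]$ to $\X(\Gm)$; the latter group is uniquely $p$-divisible. Let $v\in Y$ be primitive and let $S$ be the corresponding subtorus.

Let $K$ be an indecomposable perverse sheaf supported on $S$, and suppose that $K\ast\L_\chi=0$ for some $\chi$. Then $K$ has Euler characteristic zero, so its constituents are shifted multiplicative local systems on $S$ (\cite{GL}; see \cite[\S7]{De13}). As $K$ is indecomposable, they are all equal to a single $\L_\theta[1]$. Then $K\ast\L_\chi\neq0$ exactly when $\chi(v)=\theta$.

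Hence $\chi_1(v)=\chi_2(v)$ if and only if some such $K$ has nonzero convolution with both $\L_{\chi_1}$ and $\L_{\chi_2}$. By Lemmas \ref{localize} and \ref{torus}, this condition is preserved by $\Phi$. So there is a function $f_v$ on $\X(\Gm)$ such that
\[
\beta(\chi)(\psi v)=f_v(\chi(v))\quad\text{for all }\chi.
\]
For distinct basis vectors $v_i,v_j$ of $Y$ we get $f_{v_i+v_j}(xy)=f_{v_i}(x)f_{v_j}(y)$. Since $r\geq2$, it follows that each $f_{v_i}/f_{v_i}(1)$ is a homomorphism. Therefore $\chi\mapsto\beta(\chi)/\beta(1)$ is a homomorphism. The element $\beta(1)$ is fixed by $W'$. By Theorem \ref{main3} the group $G'$ is semisimple, so $\beta(1)$ has finite order. Hence $\beta$ preserves elements of finite order.\qed

\section{Towards general algebraic groups}
Theorem \ref{main1} and Remark \ref{unip} give one description of the packets for both unipotent and reductive groups: they are indexed by the minimal ideals of $\DG$. It is natural to expect the same for every affine algebraic group, but we have not proved this. In the framework of \cite{De13}, the essential case is that of the category $e_\L\DG$ attached to a Heisenberg admissible pair. Our arguments use duality, Artin's theorem, the Mellin transform and the cell theory of the Hecke category. To extend them, one would need the last two in that twisted setting.

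Two questions also remain for reductive groups. We have not classified the ideals of $\D$ which are not minimal. We also do not know whether Theorem \ref{main4} holds in rank one.

\appendix
\section{Appendix: Parameters of infinite order}
The argument below is a version of the usual reduction to a Levi subgroup in the Jordan decomposition. It uses only the results up to \S\ref{mellin}.

\begin{prop}\label{levi}
Let $\chi\in\X(T)$. The roots $\alpha$ for which $\alpha^{\vee*}\L_\chi$ has finite order are the roots of a Levi subgroup $M\supset T$, and $W_\chi\subset W_M$. We can write $\L_\chi=\L_{\chi_0}\otimes\mathcal N|_T$, where $\chi_0$ has finite order and $\mathcal N$ is a multiplicative local system on $M$. Parabolic induction of $K\otimes\mathcal N$ defines a $t$-exact equivalence $\C^M_{W_M\chi_0}\to\C^G_{W\chi}$ which is compatible with convolution.
\end{prop}
\begin{proof}
Regard $\chi$ as a homomorphism from the cocharacter lattice to $\X(\Gm)\otimes\Q$, and compose it with a general linear form. We obtain a rational weight $\lambda$ which vanishes on exactly the coroots in question. This defines $M$, and $W_M$ is the stabilizer of $\lambda$. After conjugating $\chi$, we may assume that $M$ is the Levi subgroup of a parabolic subgroup $P=MU_P$ containing $B$. Let $Z$ be the connected center of $M$. We claim that
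\begin{equation}\label{center}
(w\chi)|_Z=\chi|_Z\iff w\in W_M .
\end{equation}
Indeed, the left side implies that $w\lambda-\lambda$ lies in the span of the roots of $M$. This span is orthogonal to $\lambda$ for any invariant inner product. Since $w\lambda$ and $\lambda$ have the same length, they are equal. The other implication is clear. In particular $W_\chi\subset W_M$.

The torus $T\cap[M,M]$ is a direct factor of $T$, and $\chi$ has finite order on it. This gives $\chi_0$ and $\mathcal N$. Tensoring by $\mathcal N$ is a $t$-exact monoidal autoequivalence of $\D_M(M)$. So it remains to show that $\ind_P^G:\C^M_{W_M\chi}\to\C^G_{W\chi}$ is an equivalence compatible with convolution. It is $t$-exact by \cite{BY}.

Let $A\in\C^G_{W\chi}$. By the Springer decomposition for $M$, the complex $e_{U_P}\ast A$ is a summand of $\av_{P/B}\HC(A)$. So it is monodromic for left translation by $Z$. Let $\rho(A)$ be its summand with generalized monodromy $\chi|_Z$. The left and right monodromies of $Z$ agree on conjugation equivariant complexes, so $\rho$ is compatible with convolution.

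By (\ref{center}), $e_U\ast\rho(A)$ is the part of $\HC(A)$ with monodromy in $W_M\chi$. Its constituents $IC_{w,\chi_1}$ satisfy $w\chi_1=\chi_1$ with $\chi_1\in W_M\chi$, so $w\in W_M$. Hence it is supported on $P$. So is $\rho(A)$, which is a summand of its average over $P/B$. Thus $\rho$ is the component of parabolic restriction in $\C^M_{W_M\chi}$, and it is left adjoint to $\ind_P^G$.

The counit $\rho(\ind_P^GK)\to K$ is an isomorphism. It suffices to check this for $K=\CH_M(X)$, after applying $\HC_M$. In the filtration of Lemma \ref{hcch}(ii), the terms with $w\in W_M$ make up $\HC_M(K)$. By (\ref{center}), the other terms do not have monodromy $\chi|_Z$, so they do not contribute.

Finally, suppose that $\rho(A)=0$. Then $\HC(A)\ast\L_\chi=0$, and so $A\ast I_\chi=0$. By Lemma \ref{blocks} and Proposition \ref{detect}(i), we get $A=0$. Thus $\ind_P^G$ is fully faithful and has a conservative left adjoint, so it is an equivalence.
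\end{proof}

\end{document}
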